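\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\ab}[1]{{\mathbf{#1}}}
\newcommand{\A}{\ab{A}}
\newcommand{\B}{\ab{B}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\core}{\mathrm{core}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\title[The finite basis problem for Mal'cev algebras]{Undecidability of the finite basis problem for Mal'cev algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Tarski's finite basis problem remains undecidable in congruence permutable varieties. No algorithm decides whether a finite loop has a finite basis of identities, and the same holds for finite solvable expansions of elementary abelian $2$-groups.
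\end{abstract}
\maketitle

\section{Motivation}\label{sec:mot}

By a theorem of S.\ Oates and M.\ B.\ Powell \cite{OP64}, all identities of a finite group follow from finitely many of them. An algebra with this property is called \emph{finitely based}. Not every finite algebra is finitely based, and A.\ Tarski asked whether the property can be recognized from the operation tables. R.\ McKenzie \cite{McK96} proved that it cannot, and R.\ Willard \cite{Wil97} gave a second proof.

The algebras in both proofs have a semilattice operation. If a finite algebra of finite type with such an operation generates a congruence modular variety, then this variety is congruence distributive, and the algebra is finitely based by Baker's theorem \cite{Bak77}. Hence these constructions give no information on loops, quasigroups, or groups with additional operations. All of the latter have a \emph{Mal'cev term}, that is, a term $m$ with $m(x,x,y)=y=m(y,x,x)$. This leaves the following case of Tarski's problem.

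\begin{que}\label{que:main}
Is there an algorithm that decides whether a finite algebra of finite type with a Mal'cev term is finitely based?
\end{que}

Let us recall what is known. Besides finite groups, all finite associative rings are finitely based \cite{Kru73,Lvo73}. In a congruence modular variety of finite type, a finite algebra is finitely based if it generates a residually small variety \cite{McK87}, or if it is nilpotent and a direct product of algebras of prime power order \cite{VL83}, \cite[Chapter~14]{FM87}. On the other hand, there are nonfinitely based finite nonassociative rings \cite{Pol76}, loops \cite{VL79} and pointed groups \cite{Bry82}. I.\ M.\ Isaev \cite{Isa89} even found a finite nonassociative ring that lies in no locally finite finitely based variety. A recent survey is \cite{Dre26}. To our knowledge, Question~\ref{que:main} has remained open, also for the larger class of algebras generating congruence modular varieties. We answer it in the negative, and the answer is easiest to state for loops.

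\begin{thm}\label{thm:loops}
There is no algorithm that decides from the multiplication table of a finite loop whether this loop is finitely based.
\end{thm}

Our construction is related to an idea of E.\ Aichinger, M.\ Lazi\'c and N.\ Mudrinski \cite{ALM16}. If a pair $(\delta,\varepsilon)$ splits a congruence lattice, they define congruence preserving functions with values in one $\varepsilon$-class separately on each $\delta$-class \cite[Proposition~3.1]{ALM16}. Their main examples test whether all of $n$ arguments lie in a given class. These tests are absorbing functions of unbounded essential arity, which is their obstacle to finite generation \cite[Section~7]{ALM16}. They also observe that the tests that return one of their arguments in case of success can all be composed from a binary one \cite[Lemma~10.1]{ALM16}.

We use similar tests, which we call \emph{guards}, against finite sets of identities. Let $L$ be a finite vector space over $\F$, and add up the tests ``$x_1,\ldots,x_n\in\ker\varphi$'' over all linear forms $\varphi$ on $L$. The sum is $1$ if $x_1,\ldots,x_n$ span $L$, and $0$ otherwise. Thus identities in fewer than $\dim L$ variables cannot distinguish it from $0$. Long products of operators are also behind the examples in \cite{Pol76,Isa89}. The new step is that finitely many identities can split a long product of guards into two copies of itself. In this way, we force the sums to satisfy the relations of an arbitrary finitely presented $\F$-algebra, and they have to vanish exactly if this $\F$-algebra is zero. Functions of the kind constructed in \cite{ALM16} also appear in passing from expanded groups to loops. Our proof does not depend on \cite{McK96,Wil97}.

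\section{Results}\label{sec:results}

Our terminology follows \cite{BS81} and, for commutators, \cite{FM87}. All algebras have finite type, and $\Var(\A)$ is the variety generated by $\A$. A loop is considered as an algebra with multiplication, two divisions, and the neutral element $0$.

\begin{de}\label{de:fb}
A finite algebra $\A$ is
\begin{enumerate}
\item \emph{finitely based} if $\Var(\A)$ can be defined by finitely many identities;
\item \emph{finitely based in the finite} if some finitely based variety has the same finite members as $\Var(\A)$;
\item \emph{inherently nonfinitely based} if no locally finite finitely based variety contains $\A$.
\end{enumerate}
\end{de}

All vector spaces are over $\F$. An \emph{expanded space} is an algebra $(A,+,0,f_2,\ldots,f_n)$ in which $(A,+,0)$ is a vector space and the $f_j$ are unary operations with $f_j(0)=0$; they need not be linear. It has the Mal'cev term $x+y+z$. We call it \emph{metabelian} if it has an abelian congruence with abelian quotient.

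By a \emph{ring}, we will mean an associative $\F$-algebra with $1$, where $1=0$ is allowed. Modules are unital. Our main result translates properties of rings into finite basis properties.

\begin{thm}\label{thm:main}
From a finite presentation of a ring $\Lambda$, one can compute a finite metabelian expanded space $\A$ and a finite loop $\ab{K}$ such that each $\ab{C}\in\{\A,\ab{K}\}$ has the following properties.
\begin{enumerate}
\item\label{it:m1} If $\Lambda=0$, then $\ab{C}$ is finitely based.
\item\label{it:m2} If $\Lambda\neq0$, then $\ab{C}$ is inherently nonfinitely based.
\item\label{it:m3} $\ab{C}$ is finitely based in the finite if and only if $\Lambda$ has no nonzero finite module.
\end{enumerate}
\end{thm}

From this, we obtain the following extension of Theorem~\ref{thm:loops}.

\begin{thm}\label{thm:undec}
Each of the three properties in Definition~\ref{de:fb} is undecidable for finite metabelian expanded spaces, and also for finite loops.
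\end{thm}

Both theorems are proved in Section~\ref{sec:proofs}. The algebra $\A$ is constructed in Sections~\ref{sec:guards} to~\ref{sec:models}, and the loop $\ab{K}$ in Section~\ref{sec:loops}.

\section{Preliminaries from equational logic}\label{sec:prelim}

For a variety $\cU$ and $k\in\N$, let $\cU^{(k)}$ be the variety defined by the identities of $\cU$ in at most $k$ variables. An algebra lies in $\cU^{(k)}$ if and only if all its $k$-generated subalgebras lie in $\cU$.

\begin{pro}[\cite{Bir35}]\label{pro:birkhoff}
If $\A$ is a finite algebra, then $\Var(\A)^{(k)}$ is finitely based for every $k\in\N$.
\end{pro}

Every finitely based variety that contains $\A$ contains $\Var(\A)^{(k)}$ for all large $k$. Together with Proposition~\ref{pro:birkhoff}, this gives the following standard criteria.

\begin{lem}\label{lem:crit}
Let $\A$ be a finite algebra, and let $\cU:=\Var(\A)$. Then $\A$ is
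\begin{enumerate}
\item finitely based if and only if $\cU^{(k)}=\cU$ for all large $k$;
\item finitely based in the finite if and only if, for all large $k$, the finite members of $\cU^{(k)}$ lie in $\cU$;
\item inherently nonfinitely based if and only if every $\cU^{(k)}$ contains an infinite finitely generated algebra.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:termeq}
The properties in Definition~\ref{de:fb} are invariant under term equivalence.
\end{lem}

\begin{proof}
Let $\A$ and $\A'$ be term equivalent, and express the operations of each of them by terms of the other. Finitely many identities state that translating back and forth returns the original operations. They define finitely based varieties $\mathcal{E}\ni\A$ and $\mathcal{E}'\ni\A'$. The translation is a bijection between $\mathcal{E}$ and $\mathcal{E}'$ that preserves universes, subalgebras, homomorphisms and products, and it takes finitely based subvarieties to finitely based subvarieties. The claim follows because in Definition~\ref{de:fb} it suffices to consider subvarieties of $\mathcal{E}$ and $\mathcal{E}'$, respectively.
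\end{proof}

\section{Guards}\label{sec:guards}

For a statement $\Phi$, we let $[\Phi]\in\F$ be $1$ if $\Phi$ is true, and $0$ otherwise. Let $L$ and $M$ be vector spaces, and let $H$ be a subspace of $L$. The function $(x,m)\mapsto[x\in H]\,m$ is the analogue of the modified binary projection in \cite[Section~10]{ALM16}. We need an equational description of direct sums of such functions.

\begin{de}\label{de:guard}
A \emph{guard} of $L$ on $M$ is a family $(z(x))_{x\in L}$ of pairwise commuting idempotent linear maps of $M$ such that for all $x,y,x_1,x_2,x_3\in L$,
\begin{enumerate}
\item[(G1)] $z(0)=\id$,
\item[(G2)] $z(x)z(y)=z(x)z(x+y)$,
\item[(G3)] $\prod_{\emptyset\neq I\subseteq\{1,2,3\}}\bigl(\id+z(\sum_{i\in I}x_i)\bigr)=0$.
\end{enumerate}
For $\bar{x}=(x_1,\ldots,x_n)\in L^n$, we write $z(\bar{x}):=z(x_1)\cdots z(x_n)$.
\end{de}

Suppose that $M\neq0$ and that $z(x)=[x\in H]\,\id$ for a subset $H$ of $L$. Then (G1) and (G2) say that $H$ is a subspace, and (G3) says that any three vectors are linearly dependent modulo $H$. Hence $z$ is a guard if and only if $H$ is a subspace of codimension at most $2$. We call such subspaces \emph{large}.

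\begin{lem}\label{lem:spectrum}
Let $z$ be a guard of a finite space $L$ on $M$. For $H\subseteq L$, let
\[
z_H:=\prod_{x\in H}z(x)\prod_{x\in L\setminus H}(\id+z(x)).
\]
Then the $z_H$ are orthogonal idempotents with sum $\id$, and $z(x)z_H=[x\in H]\,z_H$ for all $x\in L$. Furthermore, $z_H=0$ unless $H$ is a large subspace.
\end{lem}

\begin{proof}
The first assertions hold for every finite family of commuting idempotents. If $z_H\neq0$, then $z$ restricts to the guard $x\mapsto[x\in H]\,\id$ on the nonzero space $z_HM$, and so $H$ is a large subspace.
\end{proof}

\section{Two varieties associated with a ring}\label{sec:varieties}

In Sections~\ref{sec:varieties} to~\ref{sec:models}, we fix a ring $\Lambda$ given by generators $\gamma_1,\ldots,\gamma_r$ and relations
\begin{equation}\label{eq:pres}
\begin{gathered}
\gamma_1=1,\\
\gamma_i+\gamma_j=\gamma_l \ \text{ for }(i,j,l)\in S,\qquad
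\gamma_i\gamma_j=\gamma_l \ \text{ for }(i,j,l)\in P,
\end{gathered}
\end{equation}
where $S,P\subseteq\{1,\ldots,r\}^3$ and $(1,i,i)\in P$ for all $i$. Every finite presentation can be brought into this form effectively: we introduce a generator for each subterm of the relations, and we write an equation $\gamma_i=\gamma_j$ as $\gamma_1\gamma_i=\gamma_j$.

\begin{de}\label{de:W}
Let $\cW$ be the class of expanded spaces $\B$ of the following form. The space $B$ is a direct sum $L\oplus M_0\oplus M_1\oplus M_2\oplus M_3$, and there are three kinds of unary operations.
\begin{enumerate}
\item The projections $\lambda,e_0,e_1,e_2,e_3$ onto the five summands.
\item The \emph{arrows} $b_i,c_i$ (for $1\le i\le r$) and $d,g,h,t$. These are linear maps
\[
M_0\xrightarrow{\ b_i\ }M_1\xrightarrow{\ c_i,\,d\ }M_2\xrightarrow{\ g\ }M_3\xrightarrow{\ h\ }M_0,
\qquad M_1\xrightarrow{\ t\ }M_3,
\]
each extended by $0$ on the other summands.
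\item Four operations that encode guards of $L$, namely $u$ on $M_1$, $p$ and $q$ on $M_2$, and $v$ on $M_3$. A guard $z$ on $M_j$ is encoded by the operation
\[
\hat{z}(x+m_0+m_1+m_2+m_3):=z(x)\,m_j\qquad(x\in L,\ m_i\in M_i).
\]
\end{enumerate}
We require that $p(x)$ commutes with $q(y)$ for all $x,y\in L$, and that for all $x\in L$ and all $i$:
\begin{enumerate}
\item[(W1)] $t\,u(x)=v(x)\,t$, \ $c_i\,u(x)=p(x)\,c_i$, \ $d\,u(x)=p(x)q(x)\,d$, \ and \ $g\,q(x)=v(x)\,g$;
\item[(W2)] $g\,c_i=t\,b_i\,h\,t$;
\item[(W3)] $h\,g\,d=h\,t$;
\item[(W4)] $b_i+b_j=b_l$ for $(i,j,l)\in S$, and $c_i\,b_j=d\,b_l$ for $(i,j,l)\in P$.
\end{enumerate}
\end{de}

The class $\cW$ is a finitely based variety. Indeed, the decomposition of $B$ means that the five projections are orthogonal idempotent linear maps with sum $\id$. An arrow $a$ from $M_i$ to $M_j$ is a linear map with $a=e_jae_i$. A guard operation on $M_j$ satisfies $\hat{z}(y)=e_j\hat{z}(\lambda y+e_jy)$. The remaining requirements are finite in number, and they become identities when $z(x)m$ is written as $\hat{z}(\lambda x+e_jm)$.

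For $\B\in\cW$, $n\in\N$ and $\bar{x}\in L^n$, we define linear maps of $M_0$ by
\[
\Gamma_i(\bar{x}):=h\,t\,u(\bar{x})\,b_i\qquad(1\le i\le r).
\]

\begin{de}\label{de:V}
Let $\cV$ be the subvariety of $\cW$ defined by the identities $\Gamma_i(x_1,\ldots,x_n)=0$ for all $i$ and all $n\in\N$.
\end{de}

The next lemma contains the duplication of guards mentioned in Section~\ref{sec:mot}.

\begin{lem}\label{lem:relations}
Let $\B\in\cW$ and $\bar{x}\in L^n$. Then $\Gamma_i(\bar{x})+\Gamma_j(\bar{x})=\Gamma_l(\bar{x})$ for $(i,j,l)\in S$, and $\Gamma_i(\bar{x})\Gamma_j(\bar{x})=\Gamma_l(\bar{x})$ for $(i,j,l)\in P$.
\end{lem}

\begin{proof}
The first equation is immediate from (W4). For the second one, we note that the equations in (W1) remain true with $\bar{x}$ in place of $x$. Therefore
\begin{align*}
\Gamma_i(\bar{x})\Gamma_j(\bar{x})
&=h\,v(\bar{x})\,t\,b_i\,h\,t\,u(\bar{x})\,b_j&&\text{by (W1)}\\
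&=h\,v(\bar{x})\,g\,c_i\,u(\bar{x})\,b_j&&\text{by (W2)}\\
&=h\,g\,q(\bar{x})\,p(\bar{x})\,c_i\,b_j&&\text{by (W1)}\\
&=h\,g\,p(\bar{x})\,q(\bar{x})\,d\,b_l&&\text{by (W4)}\\
&=h\,g\,d\,u(\bar{x})\,b_l&&\text{by (W1)}\\
&=\Gamma_l(\bar{x})&&\text{by (W3)}.\qedhere
\end{align*}
\end{proof}

\begin{pro}\label{pro:collapse}
If $\Lambda=0$, then $\cV=\cW$. If $\Lambda$ has no nonzero finite module, then every finite member of $\cW$ lies in $\cV$.
\end{pro}

\begin{proof}
Let $\B\in\cW\setminus\cV$, and choose $\bar{x}$ such that some $\Gamma_i(\bar{x})$ is nonzero. Since $(1,i,i)\in P$, Lemma~\ref{lem:relations} gives $\Gamma_1(\bar{x})\Gamma_i(\bar{x})=\Gamma_i(\bar{x})$ for all $i$. Hence $E:=\Gamma_1(\bar{x})M_0$ is nonzero, every $\Gamma_i(\bar{x})$ maps $E$ into $E$, and $\Gamma_1(\bar{x})$ is the identity on $E$. By the same lemma, the restrictions of the $\Gamma_i(\bar{x})$ to $E$ satisfy \eqref{eq:pres}. Thus $E$ is a nonzero $\Lambda$-module, and it is finite if $\B$ is finite.
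\end{proof}

\section{A finite generator}\label{sec:generator}

We now show that $\cV$ is generated by a finite algebra, and that such an algebra can be found without knowing whether $\Lambda=0$.

Let $\B\in\cW$, and let $M:=M_0\oplus\cdots\oplus M_3$. All unary operations other than $\lambda$ take their values in $M$. Hence $M$ is an ideal (the $0$-class of a congruence), and $\B/M$ is a vector space on which $\lambda$ is the identity and all other unary operations are zero. In particular,
\begin{equation}\label{eq:dim}
\text{if $\B$ is generated by $k$ elements, then $\dim L\le k$.}
\end{equation}
We extend the maps $u(x),p(x),q(x),v(x)$ by $0$ to all of $M$. Let $R$ be the ring of linear maps of $M$ generated by these maps, the $e_j$, and the arrows.

\begin{lem}\label{lem:terms}
For every $k$-ary term $\tau$ and all $x_1,\ldots,x_k\in L$, there are $x\in L$ and $\omega_1,\ldots,\omega_k\in R$ such that for all $m_1,\ldots,m_k\in M$,
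\[
\tau(x_1+m_1,\ldots,x_k+m_k)=x+\omega_1m_1+\cdots+\omega_km_k.
\]
Consequently, $\B$ is metabelian.
\end{lem}

\begin{proof}
The variables and $0$ have this form, and the form is preserved by $+$, by the projections, and by the arrows. A guard operation $\hat{z}$ maps $x+\sum\omega_jm_j$ to $\sum z(x)\omega_jm_j$. This proves the formula. It shows that term functions are affine on products of cosets of $M$, so the congruence modulo $M$ satisfies the term condition. Clearly, $\B/M$ is abelian.
\end{proof}

Assume now that $L$ is finite. The \emph{cells} of $\B$ are the following maps, indexed by large subspaces $H,K$ of $L$, and each cell has a \emph{core}:
\[
\begin{array}{l|cccc}
\text{cell}&e_0&u_H&p_Hq_K&v_K\\ \hline
\text{core}&L&H&H\cap K&K
\end{array}
\]
Cells with different indices are treated as different, even if they are zero. Every core has codimension at most $4$. By Lemma~\ref{lem:spectrum}, the cells are orthogonal idempotents of $R$ with sum $\id_M$, and each $e_j$ and each guard map is a sum of cells. Therefore $R$ is spanned by the \emph{paths}
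\begin{equation}\label{eq:path}
\varepsilon_n\,a_n\,\varepsilon_{n-1}\cdots\varepsilon_1\,a_1\,\varepsilon_0\qquad(n\ge0),
\end{equation}
where the $\varepsilon_i$ are cells and the $a_i$ are arrows.

\begin{lem}\label{lem:paths}
Let $\B\in\cV$ with $L$ finite, and assume that the path \eqref{eq:path} is nonzero. Then $n\le5$, and $\core(\varepsilon_i)\supseteq\core(\varepsilon_0)\cap\core(\varepsilon_n)$ for all $i$.
\end{lem}

\begin{proof}
From (W1), we obtain
\begin{equation}\label{eq:inter}
\begin{gathered}
t\,u_H=v_H\,t,\qquad c_i\,u_H=p_H\,c_i,\qquad g\,q_K=v_K\,g,\\
p_Hq_K\,d\,u_{H'}=[H'=H\cap K]\,p_Hq_K\,d.
\end{gathered}
\end{equation}
For the last equation, we use $p_Hq_K\,d\,u(x)=[x\in H\cap K]\,p_Hq_K\,d$. Hence each factor $\varepsilon_ia_i\varepsilon_{i-1}$ of a nonzero path has one of the forms
\begin{equation}\label{eq:steps}
\begin{array}{lll}
v_H\,t\,u_H,&p_Hq_K\,d\,u_{H\cap K}&\text{(the core is unchanged)},\\
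v_K\,g\,p_Hq_K,&e_0\,h\,v_K&\text{(the core does not decrease)},\\
u_H\,b_j\,e_0,&p_Hq_K\,c_j\,u_H&\text{(the core does not increase)}.
\end{array}
\end{equation}

We claim that three consecutive arrows $(a_i,a_{i+1},a_{i+2})$ cannot have any of the forms
\begin{equation}\label{eq:forbidden}
(b_j,t,h),\qquad(c_l,g,h),\qquad(b_j,c_l,g),\qquad(b_j,d,g).
\end{equation}
Since $u_H$ is a sum of products $u(\bar{x})$ and $\B\in\cV$, we have
\begin{equation}\label{eq:zero}
h\,t\,u_H\,b_j=0\quad\text{for all $H$ and $j$.}
\end{equation}
This excludes the first triple. By \eqref{eq:inter} and (W2),
\[
v_K\,g\,p_Hq_K\,c_l\,u_H=v_K\,g\,c_l\,u_H=t\,u_K\,b_l\,h\,t\,u_H.
\]
By \eqref{eq:zero}, this map becomes $0$ when it is multiplied by $h$ from the left or by $b_j$ from the right. This excludes the second and the third triple. Finally, $(1,j,j)\in P$, and so \eqref{eq:inter} and (W4) yield
\[
p_Hq_K\,d\,u_{H\cap K}\,b_j=p_Hq_K\,d\,b_j=p_Hq_K\,c_1\,b_j=p_Hq_K\,c_1\,u_H\,b_j.
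\]
Thus the fourth triple reduces to the third one, and the claim is proved.

Suppose first that $e_0$ is not among the cells of the path. Then $n\le2$, and we only have to consider the middle cell $p_Hq_K$ of a path with arrows $(c_l,g)$ or $(d,g)$. In the first case, the cores at the two ends are $H$ and $K$. In the second case, they are $H\cap K$ and $K$. So the assertion holds.

Now suppose that $\varepsilon_s=e_0$. Every sequence of three composable arrows that starts at $M_0$ is listed in \eqref{eq:forbidden}. Hence at most two arrows follow $\varepsilon_s$, and they are among $b_j,c_l,d,t$. By \eqref{eq:steps}, we have $\core(\varepsilon_i)\supseteq\core(\varepsilon_n)$ for $i\ge s$. Again by \eqref{eq:forbidden}, the sequence $(a_1,\ldots,a_s)$ is a final segment of $(t,h)$ or of $(d,g,h)$. By \eqref{eq:steps}, we have $\core(\varepsilon_i)\supseteq\core(\varepsilon_0)$ for $i\le s$. Moreover, $n\le3+2$.
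\end{proof}

\begin{pro}\label{pro:generator}
From the presentation \eqref{eq:pres}, one can compute a finite algebra $\A$ with $|A|>1$ and $\Var(\A)=\cV$.
\end{pro}

\begin{proof}
Let $\mu:=8+\bigl(2^{33}(2r+4)\bigr)^6$. We first prove that an identity that fails in $\cV$ fails in a member of $\cV$ of dimension at most $\mu$. We may write the identity as $\tau\approx0$. It fails in a finitely generated $\B\in\cV$, and by \eqref{eq:dim}, the summand $L$ of $\B$ is finite. We choose $x_1,\ldots,x_k\in L$ such that the elements $x,\omega_1,\ldots,\omega_k$ from Lemma~\ref{lem:terms} are not all zero. If $x\neq0$, then the identity fails in $\B/M$, which is a direct power of a two-element member of $\cV$.

So we assume $x=0$ and $\omega_j\neq0$. Then there are cells $\varepsilon,\varepsilon'$ and an element $m\in\varepsilon M$ with $\varepsilon'\omega_jm\neq0$. Let $N:=\core(\varepsilon)\cap\core(\varepsilon')$; its codimension in $L$ is at most $8$. We call a cell \emph{good} if its core contains $N$, and \emph{bad} otherwise. Let
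\[
B':=L\oplus Rm,\qquad M':=\sum_{\zeta\text{ bad}}R\,\zeta\,R\,m,\qquad J:=N\oplus M',
\]
where $R\zeta R$ is the ideal of $R$ generated by the cell $\zeta$. Then $B'$ is the universe of a subalgebra $\B'$ of $\B$.

We check that $J$ is an ideal of $\B'$. The projections and the arrows are linear and map $J$ into $J$. Let $z$ be one of the four guards, and let $y\in L$, $y'\in N$, $w\in Rm$, $w'\in M'$. Then
\[
\hat{z}(y+y'+w+w')-\hat{z}(y+w)=z(y+y')\,w'+\bigl(z(y+y')-z(y)\bigr)w.
\]
The first summand lies in $M'$. Each subspace that indexes a good cell contains $N$, and hence it contains either both or none of $y$ and $y+y'$. Therefore $z(y+y')-z(y)$ is a sum of bad cells, and the second summand lies in $M'$, too.

For a bad cell $\zeta$, the space $\varepsilon'R\zeta R\varepsilon$ is spanned by paths that start at $\varepsilon$, pass through $\zeta$, and end at $\varepsilon'$. These paths are zero by Lemma~\ref{lem:paths}. Hence $\varepsilon'M'=0$, and so $\omega_jm\notin J$. Since
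\[
\omega_jm=\tau(x_1,\ldots,x_{j-1},x_j+m,x_{j+1},\ldots,x_k),
\]
the identity fails in $\B'/J\in\cV$.

The space $L/N$ has at most $2^{16}$ large subspaces, and so there are at most $2^{33}$ good cells. There are $2r+4$ arrows. The space $Rm/M'$ is spanned by the images of $m$ under the paths that start at $\varepsilon$, have only good cells, and have at most five arrows. Thus $\dim B'/J\le\mu$, as required.

It is decidable whether a given finite algebra lies in $\cV$, because $\cW$ is given by an explicit finite list of identities, and $\Gamma_i(\bar{x})$ only depends on the set of entries of $\bar{x}$. Hence we can list, up to isomorphism, all members of $\cV$ with at most $2^{\mu}$ elements. We let $\A$ be their direct product. The two-element algebra with $M=0$ is among the factors, and so $|A|>1$.
\end{proof}

\section{Algebras built from modules}\label{sec:models}

The converse of Proposition~\ref{pro:collapse} requires members of $\cW$ that are close to $\cV$ but not in it.

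\begin{pro}\label{pro:models}
Let $E$ be a nonzero $\Lambda$-module, and let $k\in\N$. Then there is an algebra $\B\in\cV^{(k)}\setminus\cV$, which is finite if $E$ is finite. If $E$ is infinite and cyclic, then $\B$ has an infinite finitely generated subalgebra.
\end{pro}

\begin{proof}
Let $L:=\F^{\,k+1}$, and let $L^*$ be its dual space. We set
\begin{align*}
M_0&:=E,& M_1&:=\{f\in M_2\mid f(\varphi,\psi)=f(\psi,\varphi)\text{ for all }\varphi,\psi\},\\
M_2&:=E^{L^*\times L^*},& M_3&:=E^{L^*}.
\end{align*}
The guards are given by
\begin{align*}
(u(x)f)(\varphi,\psi)&:=[\varphi(x)=\psi(x)=0]\,f(\varphi,\psi),\\
(p(x)f)(\varphi,\psi)&:=[\varphi(x)=0]\,f(\varphi,\psi),\\
(q(x)f)(\varphi,\psi)&:=[\psi(x)=0]\,f(\varphi,\psi),\\
(v(x)f)(\psi)&:=[\psi(x)=0]\,f(\psi).
\end{align*}
The map $u(x)$ preserves symmetric functions. At every argument of $f$, each of these families tests membership in a large subspace. Hence they are guards, and $p$ commutes with $q$. The arrows are given by
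\begin{align*}
(b_ie)(\varphi,\psi)&:=\gamma_ie,&(c_if)(\varphi,\psi)&:=\gamma_if(\varphi,\varphi),\\
df&:=f,&(tf)(\psi)&:=f(\psi,\psi),\\
(gf)(\psi)&:=\sum_{\varphi\in L^*}f(\varphi,\psi),&hf&:=\sum_{\psi\in L^*}f(\psi).
\end{align*}

The four equations in (W1) follow directly from these definitions. Both sides of (W2) map $f\in M_1$ to the constant function with value $\gamma_i\sum_\varphi f(\varphi,\varphi)$. For (W3), let $f\in M_1$. Since $f$ is symmetric and $2E=0$, the summands with $\varphi\neq\psi$ cancel in pairs, and we get
\[
hgdf=\sum_{\varphi,\psi}f(\varphi,\psi)=\sum_{\psi}f(\psi,\psi)=htf.
\]
The equations (W4) hold because $E$ is a $\Lambda$-module. So we have defined an algebra $\B\in\cW$.

Let $\bar{x}$ be a tuple whose entries span a subspace of codimension $j$ in $L$. Exactly $2^j$ linear forms vanish on this subspace, and therefore
\begin{equation}\label{eq:span}
\Gamma_i(\bar{x})\,e=2^j\,\gamma_ie=[\text{the entries of $\bar{x}$ span $L$}]\,\gamma_ie
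\end{equation}
for all $e\in E$. By \eqref{eq:dim}, a $k$-generated subalgebra of $\B$ meets $L$ in a proper subspace, and so it lies in $\cV$. Thus $\B\in\cV^{(k)}$. For a basis $\bar{x}$ of $L$, we have $\Gamma_1(\bar{x})=\id_E\neq0$, and hence $\B\notin\cV$. Finally, \eqref{eq:span} shows that the subalgebra generated by $L$ and an element $e\in E$ contains $\Lambda e$.
\end{proof}

\section{From expanded groups to loops}\label{sec:loops}

In this section, $\A=(A,+,0,f_2,\ldots,f_n)$ is an arbitrary finite expanded space with $|A|>1$ and $n\ge2$. We will place a simple loop on top of a matrix power (cf.\ \cite{Tay75}) of $\A$. The simple loop $\ab{Q}$ has the following table.
\[
\begin{array}{c|ccccc}
\cdot&0&1&2&3&4\\ \hline
0&0&1&2&3&4\\
1&1&2&0&4&3\\
2&2&3&4&0&1\\
3&3&4&1&2&0\\
4&4&0&3&1&2
\end{array}
\]
We note that $s\cdot s\neq0$ for all $s\neq0$.

\begin{lem}\label{lem:Q}
Every $f:Q^k\to Q$ with $f(0,\ldots,0)=0$ is a term function of $\ab{Q}$. The loop $\ab{Q}$ is finitely based, and every finitely generated member of $\Var(\ab{Q})$ is isomorphic to $\ab{Q}^m$ for some $m\ge0$.
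\end{lem}

\begin{proof}
A proper subloop has at most $|Q|/2$ elements, and there is no subloop of order $2$. Hence every nonzero element generates $\ab{Q}$. An automorphism fixes $2$, the only element with three square roots, and is therefore trivial. The loop $\ab{Q}$ is simple because its order is prime, and it is nonabelian because $1\cdot2\neq2\cdot1$.

It follows that the loop of $k$-ary term functions is a subdirect product of copies of $\ab{Q}$, indexed by the nonzero tuples in $Q^k$, and that the projection kernels $\eta_i$ are distinct maximal congruences. If $\alpha,\beta\not\le\eta_i$, then $[1,1]=[\alpha\vee\eta_i,\beta\vee\eta_i]\le(\alpha\wedge\beta)\vee\eta_i$, and so $\alpha\wedge\beta\not\le\eta_i$. Thus $\eta_i\vee\bigwedge_{j\neq i}\eta_j=1$ for all $i$. Since congruences permute, the subdirect product is the full product. This proves the first assertion.

In particular, $\ab{Q}$ has a majority term, and so $\Var(\ab{Q})$ is congruence distributive. By \cite{Bak77}, $\ab{Q}$ is finitely based. We have seen that the finitely generated free algebras are finite powers of $\ab{Q}$. By congruence distributivity, so are their homomorphic images.
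\end{proof}

Let $\B$ be an expanded space of the type of $\A$. On $B^n$, we consider the matrix units $U_{ij}$, where $U_{ij}(x)$ has the entry $x_j$ at place $i$ and $0$ elsewhere, and the maps $F_j(x):=(f_j(x_1),0,\ldots,0)$. Let $\Theta$ be the list of all $U_{ij}$ and $F_j$. For every $\theta:B^n\to B^n$ with $\theta(0)=0$, we define a binary operation on $Q\times B^n$ by
\[
\theta^\sharp\bigl((s,x),(s',x')\bigr):=
\begin{cases}
(0,\theta(x'))&\text{if }s\neq0,\\
(0,0)&\text{if }s=0.
\end{cases}
\]

\begin{de}\label{de:sharp}
The algebra $\B^\sharp$ is the direct product of the loops $\ab{Q}$ and $(B^n,+)$, expanded by $\pi(s,x):=(s,0)$ and by the operations $\theta^\sharp$ with $\theta\in\Theta$.
\end{de}

The operations $\theta^\sharp$ are instances of \cite[Proposition~3.1]{ALM16}: the normal subloop $\{0\}\times B^n$ cuts the congruence lattice of $\B^\sharp$, and they map into this subloop and are defined separately on its cosets. We write $\rho(y):=y/\pi(y)$, so that $\rho(s,x)=(0,x)$.

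\begin{lem}\label{lem:loop}
From $\A$, one can compute a finite loop $\ab{K}$ that is term equivalent to $\A^\sharp$.
\end{lem}

\begin{proof}
Let $\sigma$ be the cyclic shift of the coordinates of $A^n$. For $s,s'\in Q$, we define $\vartheta_{s,s'}:A^n\to A^n$ by
\[
\vartheta_{1,2}:=U_{12},\qquad\vartheta_{1,3}:=\id+\sigma,\qquad\vartheta_{1,4}:=\sum_{j=2}^nU_{j1}F_j,
\]
and $\vartheta_{s,s'}:=0$ for all other pairs. Each $\id+\vartheta_{s,s'}$ is a bijection that fixes $0$. Therefore
\[
(s,x)\circ(s',x'):=\bigl(s\cdot s',\ x+\vartheta_{s,s'}(x)+x'\bigr)
\]
defines a loop $\ab{K}$ with neutral element $(0,0)$, in which $Q\times\{0\}$ is a subloop isomorphic to $\ab{Q}$. The divisions of a finite loop are term functions of its multiplication, so we need not consider them separately.

Each $\vartheta_{1,a}$ is a sum of compositions of members of $\Theta$, and hence $\vartheta_{1,a}^\sharp$ is a term function of $\A^\sharp$. By Lemma~\ref{lem:Q}, there is a binary loop term $\iota_a$ that takes on $\ab{Q}$ the value $1$ at $(1,a)$ and $0$ elsewhere. We obtain $y\circ y'$ by multiplying $y\cdot y'$ with the three elements $\vartheta_{1,a}^\sharp(\iota_a(\pi y,\pi y'),y)$, where $a\in\{2,3,4\}$. Thus $\circ$ is a term function of $\A^\sharp$.

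For the converse, let $y=(s,x)$ and $y'=(s',x')$. We have $y\circ y=(s^2,0)$. For $a\in Q$, let $\kappa_a$ be a unary loop term that maps all nonzero elements of $\ab{Q}$ to $a$. Then $\tilde{a}(y):=\kappa_a(y\circ y)=(\kappa_a(s),0)$ is a term function of $\ab{K}$. So is the square of $\tilde{a}(y)\circ y$, which is $((\kappa_a(s)\cdot s)^2,0)$. The map
\[
Q\to Q^Q,\qquad s\mapsto\bigl((\kappa_a(s)\cdot s)^2\bigr)_{a\in Q}
\]
sends $0$ to the zero tuple. It sends $s\neq0$ to a tuple whose only zero entry is at the place $a$ with $a\cdot s=0$. Hence it is injective, and by Lemma~\ref{lem:Q}, it has a left inverse that is a term function of $\ab{Q}$. It follows that $\pi$ is a term function of $\ab{K}$. The equations
\[
\rho(y)\circ\pi(y)=y,\qquad y\cdot y'=(\rho y\circ\rho y')\circ(\pi y\circ\pi y')
\]
show the same for $\rho$ and for the multiplication of $\A^\sharp$.

Let $T$ be the set of all $\theta:A^n\to A^n$ with $\theta(0)=0$ for which $\theta^\sharp$ is a term function of $\ab{K}$. This set is closed under sums and compositions. It contains the maps $\vartheta_{1,a}$ because
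\[
\vartheta_{1,a}^\sharp(y,y')=\rho\bigl((\rho(y')\circ\tilde{1}(y))\circ\tilde{a}(y)\bigr)\circ\rho(y').
\]
With each linear $\theta$, it contains $\sigma\theta=\vartheta_{1,3}\theta+\theta$ and $\theta\sigma=\theta\vartheta_{1,3}+\theta$. Starting from $U_{12}$, we obtain all $U_{ij}$, and then $F_j=U_{1j}\vartheta_{1,4}$. Hence $T$ contains all members of $\Theta$.
\end{proof}

\begin{lem}\label{lem:sharp}
Let $\cU:=\Var(\A)$ and $\cU_\sharp:=\Var(\A^\sharp)$, and let $\B$ be an expanded space of the type of $\A$.
\begin{enumerate}
\item\label{it:s1} If $\B^\sharp\in\cU_\sharp^{(k+1)}$, then $\B\in\cU^{(k)}$.
\item\label{it:s2} $\B\in\cU$ if and only if $\B^\sharp\in\cU_\sharp$.
\item\label{it:s3} If $\B\in\cU^{(nk)}$, then $\B^\sharp\in\cU_\sharp^{(k)}$.
\item\label{it:s4} For all large $k$, every finitely generated $\ab{C}\in\cU_\sharp^{(k+1)}$ is isomorphic to a product $\ab{C}_0\times\B_1^\sharp\times\cdots\times\B_m^\sharp$ with $\ab{C}_0\in\cU_\sharp$ and $\B_1,\ldots,\B_m\in\cU^{(k)}$.
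\end{enumerate}
\end{lem}

\begin{proof}
\eqref{it:s1} From a term $\tau(y_1,\ldots,y_k)$, we produce a term $\tau^\sharp(y_0,\ldots,y_k)$ as follows: we replace $y_i$ by $U_{11}^\sharp(y_0,y_i)$, addition by the loop multiplication, and $f_j(\,\cdot\,)$ by $F_j^\sharp(y_0,\,\cdot\,)$. An expanded space $\B$ satisfies $\tau\approx0$ if and only if $\B^\sharp$ satisfies $\tau^\sharp\approx0$. Applying this to $\A$ and to $\B$ gives the claim.

\eqref{it:s2} The ``if''-direction follows from \eqref{it:s1}. For the other direction, we observe that $\sharp$ preserves subalgebras and homomorphic images, and that $(\A^I)^\sharp$ embeds into $(\A^\sharp)^I$ for every nonempty set $I$.

\eqref{it:s3} Any $k$ elements of $\B^\sharp$ lie in $\ab{D}^\sharp$ for an $nk$-generated subalgebra $\ab{D}$ of $\B$. Now we use \eqref{it:s2}.

\eqref{it:s4} We will use a finite basis of $\ab{Q}$, applied to the image of $\pi$, and finitely many further identities of $\A^\sharp$. We take $k$ so large that they all hold in $\ab{C}$.

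The maps $\pi$ and $\rho$ are idempotent endomorphisms of the loop reduct of $\ab{C}$ with $\pi\rho=\rho\pi=0$ and $\rho(y)\cdot\pi(y)=y$. Hence this reduct is the direct product of $Y:=\pi(C)\in\Var(\ab{Q})$ and of the vector space $X:=\rho(C)$, which we write additively. We have $\theta^\sharp(y,y')=\theta^\sharp(\pi y,\rho y')\in X$ for $\theta\in\Theta$. Thus $Y$ is finitely generated as a loop, and by Lemma~\ref{lem:Q}, we may assume $Y=Q^m$.

For $s\in Y$, we define maps of $X$ by $\theta_s(x):=\theta^\sharp(s,x)$ and $\chi_s:=\sum_j(U_{jj})_s$. The maps $(U_{jl})_s$ and $\chi_s$ are linear. Let $s\wedge s'$ and $s\vee s'$ be loop terms that take on $\ab{Q}$ the value $1$ if both arguments, respectively at least one argument, are nonzero, and the value $0$ otherwise. The following identities hold in $\A^\sharp$, and therefore in $\ab{C}$:
\begin{gather*}
\theta_0=0,\qquad\theta_s(0)=0,\qquad\theta_{s\wedge s}=\theta_s,\\
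\chi_{s'}\theta_s=\theta_s\chi_{s'}=\theta_{s\wedge s'},\qquad
\chi_{s\vee s'}=\chi_s+\chi_{s'}+\chi_{s\wedge s'}.
\end{gather*}
Let $s_i\in Q^m$ have the entry $1$ at place $i$ and $0$ elsewhere. Then the $\chi_{s_i}$ are orthogonal idempotents. So $X=X_0\oplus X_1\oplus\cdots\oplus X_m$, where $X_0$ is their common kernel and $X_i:=\chi_{s_i}X$ for $i\ge1$. If $I$ is the set of places at which $s\in Q^m$ is nonzero, then the identities yield
\[
\chi_s=\sum_{i\in I}\chi_{s_i},\qquad
\theta_s=\chi_s\theta_s=\sum_{i\in I}\theta_{s_i},\qquad
\theta_{s_i}=\chi_{s_i}\theta_{s_i}\chi_{s_i}.
\]
Hence $\ab{C}\cong\ab{C}_0\times\ab{C}_1\times\cdots\times\ab{C}_m$, where $C_0=X_0$, and $C_i=Q\times X_i$ for $i\ge1$.

On $\ab{C}_0$, the operations $\pi$ and $\theta^\sharp$ are zero. So $\ab{C}_0$ lies in the variety generated by the subalgebra $\{0\}\times A^n$ of $\A^\sharp$. On $\ab{C}_i$ with $i\ge1$, the operation $\theta^\sharp$ maps $((s,x),(s',x'))$ to $(0,\theta_{s_i}(x'))$ if $s\neq0$, and to $(0,0)$ otherwise. By further identities of $\A^\sharp$, the maps $(U_{jl})_{s_i}$ form a full system of matrix units on $X_i$, and $(F_j)_{s_i}=(U_{11})_{s_i}(F_j)_{s_i}(U_{11})_{s_i}$. Therefore $\ab{C}_i\cong\B_i^\sharp$, where $\B_i$ is the space $(U_{11})_{s_i}X_i$ with the operations $(F_j)_{s_i}$. As a homomorphic image of $\ab{C}$, the algebra $\B_i^\sharp$ lies in $\cU_\sharp^{(k+1)}$, and so $\B_i\in\cU^{(k)}$ by \eqref{it:s1}.
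\end{proof}

\begin{pro}\label{pro:transfer}
The loop $\ab{K}$ from Lemma~\ref{lem:loop} is finitely based if and only if $\A$ is, and it is finitely based in the finite if and only if $\A$ is. If $\A$ is inherently nonfinitely based, then so is $\ab{K}$.
\end{pro}

\begin{proof}
By Lemma~\ref{lem:termeq}, we may replace $\ab{K}$ by $\A^\sharp$. We use the criteria of Lemma~\ref{lem:crit} and the items of Lemma~\ref{lem:sharp}.

Let $k$ be large. If $\cU^{(k)}=\cU$, then by \eqref{it:s4} and \eqref{it:s2}, all finitely generated members of $\cU_\sharp^{(k+1)}$ lie in $\cU_\sharp$, and hence $\cU_\sharp^{(k+1)}=\cU_\sharp$. If $\B\in\cU^{(nk)}\setminus\cU$, then $\B^\sharp\in\cU_\sharp^{(k)}\setminus\cU_\sharp$ by \eqref{it:s3} and \eqref{it:s2}. This proves the first equivalence. The second one follows from the same two arguments, restricted to finite algebras.

Finally, let $\B\in\cU^{(nk)}$ be infinite and generated by a finite set $Z$. Then $\B^\sharp\in\cU_\sharp^{(k)}$ is infinite, and it is generated by $(1,0)$ and the elements $(0,(b,0,\ldots,0))$ with $b\in Z$.
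\end{proof}

\section{The proofs of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first replace $\Lambda$ by the polynomial ring over $\Lambda$ in one central variable. This changes neither whether the ring is zero nor whether it has a nonzero finite module. So we may assume that $\Lambda$ is zero or infinite. We bring its presentation into the form \eqref{eq:pres}, and we compute the algebra $\A$ with $\Var(\A)=\cV$ from Proposition~\ref{pro:generator}. It is metabelian by Lemma~\ref{lem:terms}.

If $\Lambda=0$, then $\Var(\A)=\cW$ by Proposition~\ref{pro:collapse}, which proves \eqref{it:m1}. If $\Lambda\neq0$, then we apply Proposition~\ref{pro:models} to the infinite cyclic module $E:=\Lambda$, and Lemma~\ref{lem:crit} gives \eqref{it:m2}. If $\Lambda$ has no nonzero finite module, then $\cW$ and $\Var(\A)$ have the same finite members by Proposition~\ref{pro:collapse}. If it has one, then Proposition~\ref{pro:models} provides a finite algebra in $\cV^{(k)}\setminus\cV$ for every $k$. This proves \eqref{it:m3}.

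By Proposition~\ref{pro:transfer}, the three statements carry over to the loop $\ab{K}$ from Lemma~\ref{lem:loop}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:undec} and~\ref{thm:loops}]
By \cite{Nov55,Boo59}, there is a finitely presented group $G$ with undecidable word problem. For a word $w$ in its generators, let $\Lambda_w$ be obtained from the group ring $\F[G]$ by adjoining two noncommuting generators $\alpha,\beta$ with the relations
\[
\alpha\beta=1,\qquad\alpha w\beta=0.
\]
If $w=1$ in $G$, then $\Lambda_w=0$. Assume $w\neq1$, and let $E$ be the vector space with basis $G\times\N$, on which $G$ acts by left multiplication in the first component. Let $\beta$ map this basis bijectively onto $\{1\}\times\N$. Let $\alpha$ invert this bijection on $\{1\}\times\N$ and annihilate all other basis vectors. Then $E$ is a nonzero $\Lambda_w$-module, and so $\Lambda_w\neq0$. Hence the two algebras that Theorem~\ref{thm:main} computes from $\Lambda_w$ are finitely based if $w=1$, and inherently nonfinitely based otherwise. Since these two properties exclude each other, both are undecidable. In particular, Theorem~\ref{thm:loops} holds.

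For the remaining property, we use the theorem of M.\ Bridson and H.\ Wilton \cite{BW15} that no algorithm decides whether a finitely presented group has a nontrivial finite quotient. Since the abelianization is computable, this remains true for perfect groups. Let $G$ be a finitely presented perfect group with generators $a_1,\ldots,a_n$. Let $\Lambda_G$ be obtained from $\F[G]$ by adjoining noncommuting generators $\beta_1,\ldots,\beta_n$ with the relation $\sum_i\beta_i(a_i-1)=1$.

On a nonzero finite $\Lambda_G$-module, $G$ acts nontrivially, and so it has a nontrivial finite quotient. Conversely, such a quotient is perfect and hence not a $2$-group. It therefore has a nontrivial irreducible module $E$ over $\F$. The map $E\to E^n$, $e\mapsto((a_i-1)e)_i$ is injective, and the components of a linear left inverse make $E$ a nonzero finite $\Lambda_G$-module. Now Theorem~\ref{thm:main}\,\eqref{it:m3} shows that being finitely based in the finite is undecidable in both classes.
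\end{proof}

The rings $\Lambda_w$ have no nonzero finite module: on a finite module, $\alpha\beta=1$ forces $\alpha$, $\beta$, and hence $\alpha w\beta$ to be invertible. So for $w\neq1$, we obtain finite loops that are finitely based in the finite, but inherently nonfinitely based. For finite semigroups, M.\ Sapir \cite{Sap88} proved that being finitely based in the finite implies being finitely based, an implication that S.\ Eilenberg and M.\ P.\ Sch\"utzenberger \cite{ES76} had asked about. His theorem thus has no analogue for loops.

Our construction does not cover nonassociative rings, since $u(x)$ in Proposition~\ref{pro:models} depends quadratically on $x$. We do not know whether the finite basis problem is decidable for finite nonassociative rings, or for finite nilpotent algebras with a Mal'cev term.

\end{document}
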